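\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\bj}{\mathbf j}\newcommand{\br}{\mathbf r}\newcommand{\bv}{\mathbf v}
\newcommand{\sg}{\mathsf g}\newcommand{\sq}{\mathsf q}\newcommand{\sG}{\mathsf G}
\newcommand{\sB}{\mathsf b}\newcommand{\pa}{\partial}\newcommand{\e}{\varepsilon}
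\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\diag}{\operatorname{diag}}\newcommand{\ad}{\operatorname{ad}}

\title{\bf Infinite dimensional KAM tori for reversible\\ derivative and fully nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract:} Reversible derivative and fully nonlinear Klein--Gordon equations on the circle, with a quadratic part that violates the null condition, are shown to have smooth, linearly stable, almost periodic solutions filling infinite dimensional invariant tori. This holds for every positive mass, without external parameters.
\\[1.5mm]
{\sc AMS subject classification}: 37K55, 35L70, 35B15.

\section{Introduction}

Two problems have driven KAM theory for PDEs: to allow derivatives in the nonlinearity, and to pass from finitely to infinitely many frequencies in a fixed equation. This paper treats both at once for the wave equation
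\begin{equation}\label{NLW}
u_{tt}-u_{xx}+mu=g(u,u_x,u_t,u_{xx},u_{xt})\,,\qquad x\in\T:=\R/2\pi\Z\,,\quad m>0\,.
\end{equation}

For dispersive equations the first problem is well understood, even at the quasi-linear level, see Baldi--Berti--Montalto \cite{BBM}. Much less is known for \eqref{NLW}, whose linear frequencies are asymptotically equidistant. Bourgain \cite{B99} found periodic solutions of
\begin{equation}\label{Bou}
u_{tt}-u_{xx}+mu+u_t^2=0\,,
\end{equation}
and Craig \cite{C} asked about more general derivative wave equations. Berti--Biasco--Procesi \cite{BBP} constructed quasi-periodic solutions for reversible nonlinearities with one derivative and a cubic leading term. They pointed to the blow-up theorem of Klainerman--Majda \cite{KM} as a possible sign that one derivative is the limit. With two derivatives, Berti--Feola--Procesi--Terracina \cite{BFPT} proved reducibility of the forced linear equation.

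The second problem was first solved with infinitely many external parameters, by Bourgain \cite{B96,B05} and P\"oschel \cite{P}; see also \cite{CY} for the semilinear wave equation and \cite{CMP} for a forced quasi-linear Airy equation. Without such parameters, infinite dimensional tori were obtained for the semilinear Schr\"odinger equation by Bernier--Gr\'ebert--Robert \cite{BGR}, and full dimensional ones by Bernier--Procesi \cite{BP}. Very recently Wu--Yuan \cite{WY} and Huang \cite{Hu} reached perturbations of the mKdV and Benjamin--Ono equations. In these four works the dispersion is superlinear and the nonlinearity has lower order than the linear part. We know of no such result for a derivative or quasi-linear wave equation.

\subsection{Main results}

Let $g$ be real and $C^\infty$ near $0\in\R^5$, with $g(0)=0$, $dg(0)=0$, and reversible:
\begin{equation}\label{rev}
g(u,-u_x,-u_t,u_{xx},u_{xt})=g(u,u_x,u_t,u_{xx},u_{xt})\,.
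\end{equation}
Denoting by $g^{(2)}$ the quadratic part of $g$, we assume one of the following.
\begin{description}
\item[(N1)] {\sc Derivative case, $d:=1$.} $g=g(u,u_x,u_t)$ and $g^{(2)}(0,1,-1)\neq0$.
\item[(N2)] {\sc Fully nonlinear case, $d:=2$.} $g^{(2)}(0,0,0,1,-1)\neq0$.
\end{description}
The torus $\T^\N$ carries the product topology, and a product of intervals carries the product of the uniform probabilities.

\begin{theorem}\label{main}
Let $m>0$ be arbitrary and let $g$ satisfy \eqref{rev} and {\rm(N1)} or {\rm(N2)}. For every $\e>0$ and $s\in\N$ there are integers $0<j_1<j_2<\dots$, numbers $\delta_n>0$ and a compact set $\cP\subset\prod_n[\delta_n,2\delta_n]$ of probability at least $1-\e$, such that each $\xi\in\cP$ determines $\omega\in\R^\N$ and a continuous $U:\T^\N\to\R$ with the following properties.
\begin{enumerate}
\item {\bf(Existence)} For every $\varphi\in\T^\N$,
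\[
u_\varphi(t,x):=U\big((\varphi_n+j_nx-\omega_nt)_{n\geq1}\big)
\]
is a global $C^\infty$ solution of \eqref{NLW}. All its derivatives are bounded and almost periodic, and those of order at most $s$ are bounded by $\e$.
\item {\bf(Infinite dimension)} The $\omega_n$ are rationally independent, and $\varphi\mapsto(u_\varphi,\pa_tu_\varphi)_{|t=0}$ embeds $\T^\N$ in $C^\infty(\T)^2$. No $u_\varphi$ is quasi-periodic.
\item {\bf(Linear stability)} The solutions $h$ of the equation linearized at $u_\varphi$ satisfy
\[
\|(h,h_t)(t)\|_{H^1\times L^2}\le C(1+|t|)\,\|(h,h_t)(0)\|_{H^1\times L^2}\,,\qquad t\in\R\,.
\]
\end{enumerate}
\end{theorem}

The solution is a limit of quasi-periodic solutions with $n\to\infty$ frequencies, and $\xi_n$ is the squared amplitude with which the $n$-th wave is added. Some comments are in order.

\begin{enumerate}
\item {\bf Examples.} Bourgain's equation \eqref{Bou} satisfies (N1). The equation $u_{tt}-\sigma(u_{xx})+mu=0$, with $\sigma(0)=0$, $\sigma'(0)=1$, $\sigma''(0)\ne0$, satisfies (N2). Then $y=u_x$ solves the quasi-linear string equation $y_{tt}-\sigma(y_x)_x+my=0$.
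\item {\bf Plasma oscillations.} The Euler--Poisson system for electrons,
\[
\varrho_t+(\varrho v)_x=0\,,\qquad v_t+vv_x+p(\varrho)_x/\varrho=E\,,\qquad E_x=\varrho-1\,,
\]
is solved in Lagrangian variables by $x=y+u_y$, $\varrho=(1+u_{yy})^{-1}$, $E=-u_y$, whenever $u_{tt}+p(\varrho)-p(1)+u=0$. After a rescaling, Theorem \ref{main} applies to this equation for every spatial period if $p'(1)>0$ and $p''(1)+2p'(1)\neq0$, in particular for $p=\varrho^\gamma$, $\gamma>0$. On the line, Guo--Han--Zhang \cite{GHZ} excluded shocks for $\gamma=3$ by dispersive decay, which is not available on the circle.
\item {\bf Reversibility and mass.} Condition \eqref{rev} is invariance under $(t,x)\mapsto(-t,-x)$, a symmetry proposed in \cite{BBP} as an alternative to separate reversibility in $t$ and $x$. Neither it nor $m\ne0$ can simply be dropped, see \cite[Propositions 1.1, 1.2]{BBP}.
\item {\bf Null condition.} Changing $x$ into $-x$, one may replace $-1$ by $1$ in (N1), (N2). So the hypothesis is that the top order quadratic form is not a multiple of the null form $u_t^2-u_x^2$, resp.\ $u_{xt}^2-u_{xx}^2$. It holds for an open and dense set of reversible $g$. The terms that form singularities when $m=0$ are those that provide the twist.
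\item {\bf Limitations.} The sites $j_n$ are sparse and the $\delta_n$ decay very fast, so the tori are not full dimensional. Nonlinearities depending on $x$, or starting at cubic order as in \cite{BBP}, are not covered.
\end{enumerate}

\subsection{About the proof of Theorem \ref{main}}

\noindent{\bf Adding one wave at a time.} This is the scheme of P\"oschel \cite{P}, used with internal parameters in \cite{BB,BGR,BP,WY,Hu}. Its difficulty is to propagate non-degeneracy through infinitely many steps. The closest precedent is \cite{Hu}, where each new site is chosen very high, the common transport is subtracted from the frequencies, and the twist of the new mode dominates.
\smallskip

\noindent{\bf Null coordinates.} As in \cite{BFPT}, we factor the linearized operator into two transport operators. We straighten both with a single change of $(t,x)$, in the spirit of Lewy's characteristic coordinates \cite{L}. This leaves a Dirac operator with a bounded potential. The solution, the coordinates and the Floquet transformation then solve one triangular system, which has an approximate inverse in the sense of Zehnder \cite{Z}. One Nash--Moser iteration finds them all.
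\smallskip

\noindent{\bf Twist from the lack of dispersion.} A wave with large wave number $j$ resonates with its second harmonic up to $O(1/j)$. This produces a twist of size $j^{2d-1}$, whose leading coefficient cannot vanish on any of the previous tori (Proposition \ref{twist}).
\smallskip

\noindent{\bf Slow divisors.} The effect of the new wave on the other frequencies may be as large as its own twist. We only prove that it is not larger. This settles all divisors except those with a bounded multiple of the new frequency. The ones that remain are governed by the quadratic forms $\eta^2-k\eta j+j^2$, and we control them by an arithmetic choice of $j$ (Lemma \ref{slow}).

\section{Traveling waves formalism}

Fix $n\ge0$ and distinct positive integers $\bj=(j_1,\dots,j_n)$. We look for quasi-periodic traveling waves $u=U(\bj x-\omega t)$, as in \cite{BFM}, with $U$ real and even on $\T^n$. On functions of $\theta\in\T^n$ we set $\pa_x:=\bj\cdot\pa_\theta$ and $\pa_t:=-\omega\cdot\pa_\theta$. The equation is
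\[
E_1:=F(U,\omega):=\pa_t^2U-\pa_x^2U+mU-g(\mathsf DU)=0\,,\qquad \mathsf DU:=(U,\pa_xU,\pa_tU,\pa_x^2U,\pa_x\pa_tU)\,.
\]
We use the norms $\|f\|_s=\sum_\ell\jp\ell^s|\hat f(\ell)|$. Products, substitution in smooth functions, and composition and inversion of diffeomorphisms of $\T^n$ are smooth tame maps \cite[Part II]{Ha}. This means that they and their derivatives are estimated in $\|\cdot\|_s$ linearly in the norms $\|\cdot\|_{s+\lambda}$ of the arguments, with $\lambda$ independent of $s$. For a family depending on parameters, $\|\cdot\|_s$ is the maximum of the supremum and the Lipschitz seminorm. Smooth tame maps obey the same estimates in these norms.

\subsection{Null coordinates}

Let $g_1,\dots,g_5$ be the partial derivatives of $g$ at $\mathsf DU$. Let $v_\pm\approx\pm1$ be the roots of $v^2+g_5v=1+g_4$, and $Z_\pm:=\pa_t+v_\pm\pa_x$. Then
\[
L:=\pa_UF=(Z_++b_+)(Z_-+b_-)+V\,,
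\]
where
\begin{equation}\label{bV}
b_++b_-=-g_3\,,\quad v_-b_++v_+b_-=-g_2-Z_+v_-\,,\quad V=m-g_1-Z_+b_--b_+b_-\,.
\end{equation}
By \eqref{rev}, $v_\pm,V$ are even and $b_\pm$ are odd. We introduce as new unknowns real constants $c_\pm$, odd functions $\beta_\pm$ and even functions $\alpha_\pm$, with the equations
\[
E_2^\pm:=Z_\pm\beta_\pm+v_\pm-c_\pm=0\,,\qquad E_3^\pm:=Z_\pm\alpha_\pm-b_\pm=0\,.
\]
If $d=1$ we fix $\beta_\pm=0$ and $c_\pm=\pm1$, so that $E_2=0$ identically. Define $\mathsf t,\mathsf x$ by $\mathsf x-c_\pm\mathsf t=\beta_\pm$, and put
\begin{gather*}
c:=c_+-c_-\,,\qquad \Theta(\theta):=\theta+\bj\,\mathsf x-\omega\,\mathsf t\,,\qquad Y_\pm:=\pa_t+c_\pm\pa_x\,,\\
\rho_\pm:=1+Z_\pm\mathsf t\,,\qquad \varpi_\pm:=1+\pa_x\beta_\pm\,.
\end{gather*}
The map $\Theta$ represents the change of variables $(t,x)\mapsto(t+\mathsf t,x+\mathsf x)$. By the chain rule
\begin{equation}\label{chain}
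Z_\pm(f\circ\Theta)=\rho_\pm\,(Y_\pm f)\circ\Theta+E_2^\pm\,(\pa_xf)\circ\Theta\,.
\end{equation}
If $E_2=0$, a direct computation gives
\begin{equation}\label{jac}
c\rho_\pm=(v_+-v_-)\varpi_\mp\,,\qquad c\rho_+=v_+-c_-+Z_+\beta_-\,,\qquad \det D\Theta=\frac{c\rho_+\rho_-}{v_+-v_-}\,.
\end{equation}
Let $M_+:=(Ve^{\alpha_+-\alpha_-}/\rho_+)\circ\Theta^{-1}$, $M_-:=(e^{\alpha_--\alpha_+}/\rho_-)\circ\Theta^{-1}$, and
\begin{gather*}
\cD:=\cD^\flat+\begin{pmatrix}0&M_+\\-M_-&0\end{pmatrix},\qquad \cD^\flat:=\diag(Y_+,Y_-)\,,\\
\cA h:=\begin{pmatrix}e^{\alpha_+}(Z_-+b_-)h\\ e^{\alpha_-}h\end{pmatrix}\circ\Theta^{-1}\,,\qquad
\cB f:=\begin{pmatrix}e^{\alpha_+}f/\rho_+\\0\end{pmatrix}\circ\Theta^{-1}\,.
\end{gather*}
By \eqref{chain}, up to terms linear in $E_2,E_3$ and their derivatives,
\begin{equation}\label{equiv}
\cD\cA=\cB L\,,\qquad\text{and}\qquad \cD w=\cB f\ \Longrightarrow\ w=\cA h,\ Lh=f\ \text{ for }h:=e^{-\alpha_-}\,w_-\circ\Theta\,.
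\end{equation}

\subsection{Symbols}

A \emph{symbol} is a function $W(\ell,\eta)$ on $\Z^n\times\Z$ with values in $2\times2$ matrices. It acts on $\C^2$-valued functions of $(\theta,x)$ by
\[
W\big(e^{i(\ell'\cdot\theta+\eta x)}y\big):={\textstyle\sum_\ell}\ e^{i((\ell+\ell')\cdot\theta+\eta x)}\,W(\ell,\eta+\bj\cdot\ell')\,y\,,
\]
and in particular on functions of $\theta$ alone. On functions of $(\theta,x)$, the operator $\pa_x$ multiplies the above exponential by $i(\eta+\bj\cdot\ell')$. For $q=0,1$ let $\cS^{-q}$ be the space of symbols such that
\[
\|W\|_s:={\textstyle\sum_\ell}\jp\ell^s\sup\nolimits_\eta\jp\eta^q|W(\ell,\eta)|<\infty\qquad\forall s\,.
\]
Then $\cS^0$ is an algebra and $\cS^{-1}$ is an ideal, with tame products. Inversion is smooth tame on the elements that are invertible in the Banach algebra $(\cS^0,\|\cdot\|_0)$, as one sees by applying the derivations $\pa_{\theta_l}$. Let $\mathcal E$ be the space of symbols with diagonal entries in $\cS^{-1}$ and off-diagonal entries in $\cS^0$. The commutator with $\cD^\flat$ maps $\cS^{-1}$ tamely into $\mathcal E$.

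A \emph{site} is a pair $z=(\sigma,\eta)\in\{\pm\}\times\Z$. It is \emph{right} if $\sigma=+$ and \emph{left} otherwise. We put $-z:=(\sigma,-\eta)$ if $\eta\ne0$, and $-(\pm,0):=(\mp,0)$. The number $W_{\sigma\sigma'}(\ell,\eta')$ is the \emph{entry} $(\ell;z,z')$, where $\eta=\eta'+\bj\cdot\ell$. The sites $(+,\pm j_l)$ are \emph{tangential} and the others are \emph{normal}. An entry is \emph{resonant} if $\ell=0$ and $z=z'$, or if
\[
z=(+,\epsilon j_l)\,,\quad z'=(+,\epsilon'j_{l'})\,,\quad \ell=\epsilon e_l-\epsilon'e_{l'}\,,\qquad \epsilon,\epsilon'=\pm1\,.
\]

The operator $\cD$ commutes with the complex conjugation $\cC$. It anticommutes with the reflection $\cR$, which changes the sign of $(\theta,x)$ and of the first component. At $U=0$, $\alpha_\pm=\beta_\pm=0$, $c_\pm=\pm1$, it is diagonalized by
\[
\Phi^\circ(\eta):=\begin{pmatrix}1&im/\nu_\eta\\ i/\nu_\eta&1\end{pmatrix},\quad \nu_\eta:=\eta+{\rm sgn}(\eta)\sqrt{\eta^2+m}\,,\qquad
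\Phi^\circ(0):=\begin{pmatrix}1&1\\ i/\sqrt m&-i/\sqrt m\end{pmatrix}.
\]
The involutions $\cC':=(\Phi^\circ)^{-1}\cC\Phi^\circ$ and $\cR':=(\Phi^\circ)^{-1}\cR\Phi^\circ$ send the site $z$ to $-z$. They differ from $\cC,\cR$ only at $\eta=0$.

\subsection{The extended system}

The last unknowns are:
\begin{itemize}
\item a symbol $\Phi\in I+\cS^{-1}$ with $\cC\Phi=\Phi\cC'$ and $\cR\Phi=\Phi\cR'$;
\item real numbers $r_z=-r_{-z}$, for normal $z$, with norm $\sup\jp\eta|r_z|$;
\item a symbol $N$ supported on the resonant entries between tangential sites, which commutes with $\cC'$ and anticommutes with $\cR'$.
\end{itemize}
We write $r(\eta):=r_{(+,\eta)}$. On the tangential sites we set $r(\pm j_l):=\pm(\omega_l-c_+j_l)$, and $\br:=(r(j_1),\dots,r(j_n))$. The last equation is
\[
E_4:=\cD\Phi-\Phi\cN=0\,,\qquad \cN:=\cN_0+N\,,\quad \cN_0:=\cD^\flat+i\diag(r_z)=\pa_t+i\diag(\Lambda_z)\,,
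\]
where $\Lambda_z:=c_\sigma\eta+r_z$. Let $\mu_z:=\Lambda_z-c_+\eta$. It equals $r_z$ on right sites and $-c\eta+r_z$ on left sites. The commutator with $\cN_0$ multiplies the entry $(\ell;z,z')$ by $i(\mu_z-\mu_{z'}-\br\cdot\ell)$. In particular $[\cN_0,N]=0$.

Put $X:=(U,\omega,\beta_\pm,c_\pm,\alpha_\pm,\Phi,(r_z),N)$ and $E(X):=(E_1,E_2,E_3,E_4)$. The functions $E_1,E_2$ are even and $E_3$ is odd. Moreover $E_4\in\mathcal E$, $\cC E_4=E_4\cC'$ and $\cR E_4=-E_4\cR'$. Define
\[
\sG:=g''(\mathsf DU)[\bv,\bv]\,,\qquad \bv:=(0,1,-1,0,0)\ \text{ if }d=1\,,\qquad \bv:=(0,0,0,1,-v_+)\ \text{ if }d=2\,.
\]

\begin{definition}
$X$ is {\sc admissible} if $\mathsf DU$ takes values in a fixed small ball on which $v_\pm$ are close to $\pm1$ and $\sG\neq0$, if $c,\rho_\pm,\varpi_\pm>0$, if $\Theta$ and $\Phi$ are invertible, and if
\begin{equation}\label{adm}
\inf\nolimits_z\jp\eta|\mu_z|>0\,.
\end{equation}
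\end{definition}

These conditions are open, and $E$ is smooth tame on the admissible set.

Let $\Pi$ be the projection of functions on $\T^n$ onto $\cK:={\rm span}\{e^{\pm i\theta_l}e_+\}$, where $e_+=(1,0)$. It commutes with $\cN$, and $\cN_0\Pi=0$. The real elements of $\cK$ with $\cR'w=-w$ form the $n$-dimensional space $\cK^-$ spanned by the $\cos\theta_l\,e_+$. By parity,
\[
P_1y:=\Pi\Phi^{-1}\cA(y\cdot\pa_\theta U)\,,\qquad P_2y:=\Pi\Phi^{-1}\cB(y\cdot\pa_\omega F)
\]
map $\R^n$ into $\cK^-$.

\section{An iterative KAM theorem}

The \emph{divisors} are the quantities
\begin{itemize}
\item[(a)] $\br\cdot\ell$ and $\br\cdot\ell+c\,\bj\cdot\ell$, for $\ell\neq0$;
\item[(b)] $\br\cdot\ell-\mu_z$, for $z$ normal with $\eta=\bj\cdot\ell$;
\item[(c)] $\br\cdot\ell-\mu_z+\mu_{z'}$, for $z,z'$ normal with $\eta-\eta'=\bj\cdot\ell$ and $(\ell,z)\neq(0,z')$.
\end{itemize}
Since $\mu_{(+,\pm j_l)}=\pm\br\cdot e_l$, every non-resonant entry with a tangential site gives a divisor (a) or (b), with $\ell$ shifted by at most two unit vectors. Let $\tau:=2n+2$. We call $X$ \emph{$R$-non-resonant} if all divisors with $|\ell|\le2R$ have modulus at least $R^{-\tau}$. For a function $f$ of the parameters, its \emph{jet} is $\cJ f:=(f,\nabla f)$.

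\begin{definition}
A {\sc non-degenerate family} with $n$ sites is a family $X(\xi)$ of admissible solutions of $E(X)=0$, Lipschitz in every norm on a compact set $\cP\subset\R^n$ of positive measure, such that on $\cP$:
\begin{description}
\item[(A1)] $P_1$ and $P_2$ are invertible.
\item[(A2)] Every divisor has modulus at least $\gamma\jp\ell^{-\tau}$, for some $\gamma>0$.
\item[(A3)] $c_\pm$ and the $r_z$ are restrictions of $C^1$ functions, with $|\cJ r_z|\le C/\jp\eta$. The jets of $(\br,c)$ form a basis of $\R^{n+1}$, and so do those of $(\br,c_+)$.
\item[(A4)] $\cJ(\br\cdot\ell-\mu_z)\neq0$ for all $\ell\neq0$ and all normal $z$.
\end{description}
\end{definition}

By \eqref{adm}, (A4) also holds for $\ell=0$. For $n=0$ the parameter space is a point, of measure one. The solution $U=0$, $\Phi=\Phi^\circ$, $\Lambda_{(\pm,\eta)}=\pm\,{\rm sgn}(\eta)\sqrt{\eta^2+m}$, with ${\rm sgn}(0):=1$, is then a non-degenerate family for every $m>0$.

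\begin{theorem}[KAM theorem]\label{KAM}
Let $X$ be a non-degenerate family with sites $\bj$ on $\cP$, and let $\e>0$. There are arbitrarily large $j$ for which the following holds, for all small $\delta>0$. There is a non-degenerate family $X_+$ with sites $(\bj,j)$, on a subset of $\cP\times[\delta,2\delta]$ of relative measure at least $1-\e$, such that in every norm, at each point,
\begin{equation}\label{close}
X_+(\xi,\zeta)=X(\xi)+O(\sqrt\delta)\,,\qquad U_+(\xi,\zeta)=U(\xi)+\sqrt\zeta\,(\phi+\bar\phi)+O(\delta)\,.
\end{equation}
Here $X$ is regarded as independent of $\theta_{n+1}$, with $\omega_{n+1}:=\Lambda_{(+,j)}$. The function $\phi=\phi(\xi)$ is $e^{i\theta_{n+1}}$ times a nonzero function on $\T^n$, and $L\phi=0$.
\end{theorem}

We call \emph{Melnikov functions} the divisors and the functions in (A4). They all have the form
\begin{equation}\label{form}
f=\br\cdot\ell+cp+\text{(at most two terms $\pm r_z$)}\,,\qquad p\in\Z\,.
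\end{equation}
We shall use the following \emph{compactness argument}, on compact parameter sets. Suppose that the jets of a sequence of such functions tend to zero. By (A3), $\ell$ and $p$ are bounded. Along a subsequence they are constant, and each site is constant or tends to infinity. The limit is the jet of the function obtained by deleting the $r_z$ with $z\to\infty$. If some term is deleted, this function is a divisor (a). Hence, {\it if all Melnikov functions have nonzero jets, these jets are bounded away from zero.}

\begin{lemma}[Measure estimate]\label{meas}
Let $\mathcal F$ be a set of divisors which contains, with each divisor {\rm(c)} having $\sigma=\sigma'$, the divisor {\rm(a)} obtained by deleting $r_z,r_{z'}$. Suppose that a bounded parameter set is covered by finitely many pieces, on each of which every $f\in\mathcal F$ satisfies
\begin{equation}\label{trans}
|f|\geq\epsilon\qquad\text{or}\qquad |f(\xi+te)-f(\xi)|\geq\epsilon|t|\ \text{ for some unit vector }e\,.
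\end{equation}
Then, for large $R$, the set where $\mathcal F$ violates $R$-non-resonance has measure at most $C/R$. The constant depends only on $n$, $\epsilon$, the covering, and bounds for $c^{\pm1}$ and $\jp\eta r_z$.
\end{lemma}

\begin{proof}
By Fubini's theorem, $|\{|f|<t\}|\le Ct$ for $t<\epsilon$. First remove the set where a divisor (a) of $\mathcal F$ with $|\ell|\le2R$ is smaller than $2R^{-n-1}$ in modulus. Its measure is $O(1/R)$. This controls the divisors (c) with $\sigma=\sigma'$ and $|\eta|,|\eta'|\geq CR^{n+1}$. A divisor (c) with $\sigma\ne\sigma'$ has modulus at least $1$ unless its left site has index $O(R)$. There remain $O(R^{2n+1})$ divisors, and each removes measure $O(R^{-\tau})$.
\end{proof}

Taking dyadic $R\ge R_0$, we obtain (A2) for $\mathcal F$ outside a set of measure $C/R_0$.

Condition \eqref{trans} follows from a lower bound on the jets. Indeed, by (A3) such a bound improves to $|\cJ f|\geq\epsilon'(1+|\ell|+|p|)$. On a small ball, $c$ and all the $r_z$ are uniformly close in Lipschitz norm to their affine approximations at the centre, because for large $|\eta|$ both are small. By \eqref{form}, the resulting error in $f$ is a small multiple of $1+|\ell|+|p|$, and \eqref{trans} follows. The same is true after a Lipschitz-small perturbation of $c$ and the $r_z$, and for any bounded number of terms $\pm r_z$ in \eqref{form}.

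\section{Homological equations}\label{sec:hom}

\begin{proposition}[Approximate inverse]\label{inv}
There is $\lambda=\lambda(n)\geq1$ with the following property. Let $X$ be a Lipschitz family which is bounded in $\|\cdot\|_{2\lambda}$ and takes values in a small $\|\cdot\|_\lambda$-neighbourhood of a fixed compact set of admissible points. Suppose that $X$ is $R$-non-resonant, $R\geq2$, and that the Lipschitz norms of $P_1^{-1},P_2^{-1}$ are at most $R$. Then there is $H$ such that, with $E=E(X)$ and for all $s$,
\begin{align}
\|H\|_s&\le C_sR^\lambda\big(\|E\|_{s+\lambda}+\|X\|_{s+\lambda}\|E\|_\lambda\big)\,,\label{H1}\\
\|E+DE(X)H\|_0&\le CR^\lambda\|E\|_\lambda^2+C_sR^{\lambda-s}\big(1+\|X\|_{s+\lambda}\big)\,.\label{H2}
\end{align}
\end{proposition}

\begin{proof}
We solve $DE(X)H=-E$ modulo two kinds of errors: tame expressions that are bilinear in $E$ and the right hand side, and terms in which a tame expression of the right hand side is restricted to modes $|\ell|>R$. Both may carry a fixed power of $R$, and both are bounded as in \eqref{H2}. We write $\equiv$ for equality modulo such errors.

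Let $\chi$ be smooth and even, equal to $0$ near $0$ and to $1$ outside $(-1,1)$. Each of $Y_\pm$, $\cN_0$, $\ad_{\cN_0}$ multiplies a mode or an entry by some $i\Delta$. In each case define the multiplier $\sg:=\chi(R^\tau\Delta)/(i\Delta)$. Then $i\Delta\sg=1$ on the non-resonant modes or entries with $|\ell|\le R$. In Lipschitz norm, $\sg$ is bounded by $CR^{2\tau}\jp\ell^3$. On off-diagonal entries it gains a factor $\jp\eta^{-1}$, since there $|\Delta|\ge c|\eta|/2$ for $|\eta|\geq C\jp\ell$. So $\sg:\mathcal E\to\cS^{-1}$. As $\sg$ is an odd function of $\Delta$, it reverses parity and commutes with $N$, resp.\ $\ad_N$.

\smallskip\noindent{\sc Step 1: $N^2$ is negligible.} We have $L\pa_{\theta_l}U=\pa_{\theta_l}E_1$. By \eqref{equiv} and the definition of $E_4$, the function $\cN\Phi^{-1}\cA\pa_{\theta_l}U$ is a tame linear expression in $E$. Applying $\Pi$, so is $NP_1$. Hence $N_{|\cK^-}=O(R\|E\|_\lambda)$. Since $N$ exchanges the two eigenspaces of $\cR'$ in $\cK$, also $N^2=O(R\|E\|_\lambda)$.

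\smallskip
The operator $DE$ is triangular with respect to the groups $(U,\omega)$, $(\beta,c)$, $\alpha$, $(\Phi,r_z,N)$. So it suffices to invert its diagonal blocks in this order.

\smallskip\noindent{\sc Step 2: $L\dot U+\dot\omega\cdot\pa_\omega F=f$, with $f$ even.} Put $\dot\omega:=P_2^{-1}\Pi\Phi^{-1}\cB f$ and $y:=\Phi^{-1}\cB(f-\dot\omega\cdot\pa_\omega F)$, so that $\Pi y=0$. By Step 1, $w:=\Phi(\sg-\sg^2N)y$ satisfies $\cD w\equiv\Phi y$. By \eqref{equiv}, the even function $\dot U:=e^{-\alpha_-}w_-\circ\Theta$ is an approximate solution.

\smallskip\noindent{\sc Step 3: $Z_\pm\dot\beta_\pm-\dot c_\pm=f$, with $f$ even.} As $\rho_\pm>0$, a unique $\dot c_\pm$ makes the mean of $y:=((f+\dot c_\pm)/\rho_\pm)\circ\Theta^{-1}$ vanish. By \eqref{chain} we may take $\dot\beta_\pm:=(\sg y)\circ\Theta$. The equation $Z_\pm\dot\alpha_\pm=f$, with $f$ odd, is solved in the same way, and there the mean vanishes by parity.

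\smallskip\noindent{\sc Step 4: the Floquet equation.} Write $\dot\Phi=\Phi W$. The variation of $E_4$ is $\Phi([\cN,W]-\dot\cN)+E_4W$, where $\dot\cN=i\diag(\dot r_z)+\dot N$. So we must solve $[\cN,W]-\dot\cN=B$, where $B\in\mathcal E$ commutes with $\cC'$ and anticommutes with $\cR'$. By these symmetries the resonant part of $B$ has the form of $\dot\cN$, and we let $-\dot\cN$ equal it. Put
\[
W:=(\sg-\sg^2\ad_N+\sg^3\ad_N^2)B\,.
\]
Every term of $\ad_N^3$ contains $N^2$. Hence $[\cN,W]\equiv B+\dot\cN$.

All the operations used are tame, which gives \eqref{H1}.
\end{proof}

If $E(X)=0$, (A1) holds and the relevant divisors satisfy (A2), then $N^2=0$. The same formulas, with $\sg=1/(i\Delta)$ off the resonant modes, then solve the linearized equations exactly.

\section{High frequency analysis}\label{sec:hf}

Fix a non-degenerate family on $\cP$ with $n$ sites, and a large integer $j$. Add an angle $\theta_{n+1}$ with frequency $\Omega:=\Lambda_{(+,j)}$, and extend $N$ by zero. Then $X$ solves the system with sites $(\bj,j)$; we call it the \emph{lifted} solution. We write its Fourier indices as $(\ell,k)\in\Z^n\times\Z$ and call $k$ the \emph{harmonic}. In this section $\br$ and $\cJ$ refer to the $n$ old sites and parameters, and constants do not depend on $j$ or $\xi$ unless stated.

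\subsection{Slow divisors}

\begin{lemma}\label{asy}
Uniformly on $\cP$, $r(\eta)=\sB\eta^{-1}+\sB'\eta^{-3}+O(\eta^{-4})$ as $|\eta|\to\infty$, with $\sB$ bounded away from zero.
\end{lemma}

\begin{proof}
Let $w(\theta)$ be the column of $\Phi$ at the normal site $(+,\eta)$, normalized so that $w_+$ has mean one. In every norm $w_+=1+O(1/\eta)$ and $w_-=O(1/\eta)$. With $r=r(\eta)$, the equation $E_4=0$ reads
\begin{equation}\label{col}
(Y_+-ir)w_+=-M_+w_-\,,\qquad (Y_--i(c\eta+r))w_-=M_-w_+\,.
\end{equation}
Therefore
\[
w_-=\frac{i(M_-w_+-Y_-w_-)}{c\eta+r}\,,\qquad ir={\rm mean}(M_+w_-)\,,\qquad w_+=1+Y_+^{-1}(irw_+-M_+w_-)\,.
\]
By (A2), each round of substitutions gains one power of $1/\eta$. This gives an expansion of $r$ in powers of $1/\eta$, the same at $\pm\infty$. The even powers vanish because $r$ is odd. The bound on $\sB$ is \eqref{adm}.
\end{proof}

A Melnikov function of the lifted solution with $k\neq0$ is \emph{slow} if it is one of
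\begin{equation}\label{slowf}
kr(j)\,,\qquad kr(j)-r(\eta)\,,\qquad kr(j)-r(\eta)+r(\eta')\ \text{ with }\eta-\eta'=kj\,.
\end{equation}
Here $\eta,\eta'\neq\pm j$, since the sites are normal.

\begin{lemma}\label{slow}
Fix $K\geq1$.
\begin{enumerate}
\item[(i)] For large $j$, the jets of the Melnikov functions with $1\le|k|\le K$ that are not slow are bounded away from zero, uniformly in $j$.
\item[(ii)] For large $j$ and all integers with $\eta-\eta'=\pm j$,
\[
|\pm r(j)-r(\eta)+r(\eta')|\geq C^{-1}/\min(\jp\eta,\jp{\eta'},j)\,.
\]
\item[(iii)] For infinitely many $j$, no slow function with $1\le|k|\le K$ vanishes anywhere on $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a sequence of such functions with $j\to\infty$ and jets tending to zero. Since $\cJ(kr(j))\to0$, we may assume, as in the compactness argument, that $\ell$ and $p$ are constant and that each site is constant or tends to infinity.

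The bound on $p$ excludes the second divisor in (a) and the divisors (c) with two left sites, for which $|p|=|\bj\cdot\ell+kj|$. It also forces any left site to be constant. In (c) at least one site tends to infinity, because $|\eta-\eta'|\to\infty$. So at most one site is constant. If one is, the limit contradicts (A4) or \eqref{adm}. If none is, the limit is $\cJ(\br\cdot\ell)$. Then $\ell=0$ and all sites are right, so the function is slow, a contradiction.

(ii), (iii) For $\eta-\eta'=kj$ and $\eta\eta'\neq0$,
\begin{equation}\label{Q}
\frac kj-\frac1\eta+\frac1{\eta'}=\frac{kQ}{j\eta\eta'}\,,\qquad Q:=\eta^2-k\eta j+j^2\,.
\end{equation}
If $k=\pm1$ then $2Q=\eta^2+\eta'^2+j^2$. With Lemma \ref{asy}, this proves (ii) when $|\eta|,|\eta'|$ exceed a large constant. Otherwise one index is bounded, the other two terms are $O(1/j)$, and (ii) follows from \eqref{adm}.

For (iii) take $j\equiv1\bmod K!$. By \eqref{adm}, $|r(\eta)|$ is comparable to $1/\jp\eta$. So if a function in \eqref{slowf} vanishes, then its indices $|\eta|,|\eta'|$ are comparable to $j$.

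For the second function, Lemma \ref{asy} then gives $k\eta-j=O(1/j)$, so $k\eta=j$. This forces $k=\pm1$ and $\eta=\pm j$, which is excluded.

For the third function, Lemma \ref{asy} and \eqref{Q} give $Q=O(1)$. This is impossible for $|k|=1$. If $k=2$, then $Q=y^2$ with $\eta=j+y$, so $y\neq0$ is bounded, and the function equals
\[
2r(j)-r(j+y)-r(j-y)=-2\sB y^2j^{-3}+O(j^{-4})\neq0\,.
\]
The case $k=-2$ is symmetric. If $|k|\geq3$, then $Q=(\eta-x_kj)(\eta-(k-x_k)j)$ with $x_k$ irrational, so ${\rm dist}(x_kj,\Z)=O(1/j)$. By equidistribution, this happens only on a subset of density zero of the progression.
\end{proof}

\subsection{The approximate solution}

Let $\psi:=\Theta_{n+1}=\theta_{n+1}+j\mathsf x-\Omega\mathsf t$. Then
\begin{equation}\label{psi}
Z_+\psi=-r(j)\rho_+\,,\qquad \pa_x\psi=j\varpi_++O(1/j)\,.
\end{equation}
Define $\phi$ by
\[
\cA\phi=\Phi\big(\kappa_1e^{i\theta_{n+1}}e_+\big)\,,\qquad \kappa_1:=-icj^{1-d}\,.
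\]
By \eqref{equiv} this is possible, and $L\phi=0$. The function $\phi+\bar\phi$ is even.

The identity $\cD\cA=\cB L$ holds for every value of $\Omega$, and $\pa_\Omega\cD=-i$ on the harmonic $1$. Differentiating in $\Omega$ at $\phi$ gives $\cB(\pa_\Omega L)\phi=-i\cA\phi+\cD(\pa_\Omega\cA)\phi$. Since $\Pi\cN$ vanishes on the harmonic $1$,
\begin{equation}\label{dOm}
\Pi\Phi^{-1}\cB(\pa_\Omega L)\phi=-cj^{1-d}\,e^{i\theta_{n+1}}e_+\,.
\end{equation}

\begin{lemma}\label{series}
Fix $j$ and $K\geq2$. Suppose that the divisors with $|k|\le K+3$ satisfy {\rm(A2)}, with some constant, on a compact set $\cP'\subset\cP$. Then there is a polynomial
\[
X^0(\xi,a)=X+aX_1+\dots+a^KX_K\,,\qquad U_1=\phi+\bar\phi\,,
\]
whose coefficients are Lipschitz on $\cP'$ in every norm, such that $E(X^0)=O(a^{K+1})$. The coefficient $X_q$ contains only harmonics $|k|\le q$ with $k\equiv q\bmod2$. In particular $\omega,c_\pm,r_z$ are even in $a$. For small $a>0$, the inverses of $P_1,P_2$ at $X^0$ have size $O(a^{-1})$ and Lipschitz norm $O(a^{-2})$. The constants here depend on $j$.
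\end{lemma}

\begin{proof}
Let $\omega'$ denote the old frequencies. At order $a^q$, $q\geq2$, the equation $E_1=0$ is
\[
LU_q+\omega'_q\cdot\pa_{\omega'}F+\Omega_{q-1}(\pa_\Omega L)U_1=f_q\,,
\]
where $f_q$ is determined by the previous orders and has harmonics $|k|\le q$, $k\equiv q\bmod 2$. If $q$ is even, $\Pi\Phi^{-1}\cB f_q$ involves only the old angles. We cancel it with $\omega'_q$, by (A1), and take $\Omega_{q-1}=0$. If $q$ is odd, it is a multiple of $\cos\theta_{n+1}e_+$. We cancel it with $\Omega_{q-1}$, by \eqref{dOm}, and take $\omega'_q=0$. Then $U_q$ is given by Step 2 of Section \ref{sec:hom}, as $N^2=0$. We go up to $q=K+1$.

Once $U,\omega$ are known, the other unknowns are found order by order with the exact form of Steps 3 and 4, which preserves $|k|$.

Finally, divide the last columns of $P_1,P_2$ by $a$. The resulting matrices are smooth in $a$ and block diagonal at $a=0$. The old blocks are invertible by (A1). The new entries are nonzero by the definition of $\phi$ and by \eqref{dOm}.
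\end{proof}

\subsection{The twist}

A subscript $q$ now denotes the coefficient of $a^q$ in $X^0$, or in a function of $X^0$. Thus $r(j)_2=\Omega_2-jc_{+,2}$.

\begin{proposition}[Twist]\label{twist}
Let $\gamma>0$. There is $C$, independent of $j$ and $K$, such that the following holds for large $j$. At every $\xi$ where $X^0$ is defined and the divisors with $|k|\le3$ that are not slow satisfy {\rm(A2)} with constant $\gamma$,
\[
|r(j)_2|\geq C^{-1}j^{2d-1}\,,\qquad |\br_2|+|c_{\pm,2}|\le Cj^{2d-2}\,,\qquad |r_{z,2}|\le Cj^{2d-1}\quad\forall z\text{ normal}\,.
\]
\end{proposition}

\begin{proof}
We write $f=O(j^p)$ if $f=\sum_{|k|\le3}e^{ik\psi}f^{(k)}$, where the $f^{(k)}$ are functions on $\T^n$ of size $O(j^p)$ in every norm. For functions of the straightened variables, $\psi$ is replaced by $\theta_{n+1}$. By \eqref{psi}, a derivative costs at most a factor $j$, and $Z_+$ costs nothing. On these functions $\Phi^{\pm1}=I+O(1/j)$ if $k\neq0$, because $\jp{kj+\bj\cdot\ell}^{-1}\le C\jp\ell/j$. Let $\Pi_0$ be the projection on the harmonic zero.

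Let $[f]$ be the mean of $(f/\rho_+)\circ\Theta^{-1}$. Applying \eqref{chain} to $\mathsf t\circ\Theta^{-1}$ shows that $[1]=1$. Put
\[
\sq:=e^{-\alpha_+}\varpi_+^d/\rho_->0\,,\qquad \Gamma:=c^{-1}\big[e^{\alpha_+}\sq^2\sG\big]\,.
\]
Since $\sG$ has a sign, $\Gamma$ is bounded away from zero on $\cP$.

\smallskip\noindent{\sc Step 1: computation of $\Omega_2$.} Let $k\in\{1,2\}$ and $w=e^{ik\theta_{n+1}}(w_+,w_-)$. Suppose that the second component of $\cD w$ vanishes, that $w_+=\kappa(1+O(1/j))$ for a constant $\kappa$, and that $w_-=O(\kappa)$. As in \eqref{col}, two substitutions give $w_-=\frac{i\kappa}{kcj}(M_-+O(1/j))$. If $w=\cA h$, then \eqref{psi} yields
\begin{equation}\label{jet}
\mathsf Dh=\frac{i\kappa}{kcj}\,(ikj)^d\,e^{ik\psi}\big(\sq\bv+O(1/j)\big)\,.
\end{equation}
When $d=1$ the last two components of $\mathsf Dh$, on which $g$ does not depend, are ignored. In particular $\mathsf D\phi=i^de^{i\psi}(\sq\bv+O(1/j))$.

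Write $U_2=\Pi_0U_2+\phi^{(2)}+\overline{\phi^{(2)}}$, where $\phi^{(2)}$ has harmonic $2$. The equation for $(\Pi_0U_2,\omega'_2)$ has source $O(1)$ and involves only the old divisors. So both are $O(1)$. Next,
\[
L\phi^{(2)}=\tfrac12g''[\mathsf D\phi,\mathsf D\phi]=\tfrac12(-1)^de^{2i\psi}\big(\sq^2\sG+O(1/j)\big)\,.
\]
Apply $\Phi^{-1}\cB$ and invert $\cN$. The only slow mode is $e^{2i\theta_{n+1}}e_+$. Its coefficient in the source is $\frac12(-1)^dc\Gamma+O(1/j)$. Its eigenvalue is $i(r(2j)-2r(j))=-\frac32ir(j)(1+O(j^{-2}))$. All other modes contribute $O(1)$. So \eqref{jet} applies to $\phi^{(2)}$ with $k=2$ and $\kappa=(-1)^dic\Gamma/(3r(j))$. Hence
\[
g''[\mathsf D\phi^{(2)},\mathsf D\bar\phi]=-\frac{(-2j)^d\,\Gamma}{6jr(j)}\,e^{i\psi}\big(\sq^2\sG+O(1/j)\big)\,.
\]
This has size $j^d$. The other terms in the harmonic $1$ of $f_3$ come from $g'''$, $\Pi_0U_2$ and $\omega_2'$, and are $O(1)$. Applying $\Pi\Phi^{-1}\cB$ and \eqref{dOm},
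\begin{equation}\label{Om2}
\Omega_2=\frac{(-2)^dj^{2d-2}\,\Gamma^2}{6\,r(j)}\big(1+O(1/j)\big)\,.
\end{equation}

\noindent{\sc Step 2: computation of $c_{+,2}$.} It is zero if $d=1$. Let $d=2$. Differentiating $v_+^2+g_5v_+=1+g_4$,
\[
v_{+,1}=\frac{g''[\bv,\mathsf DU_1]}{v_+-v_-}=-e^{i\psi}\Big(\frac{\sq\sG}{v_+-v_-}+O(1/j)\Big)+{\rm c.c.}
\]
By \eqref{jac}, $\Gamma=[\sq\sG\varpi_+/(v_+-v_-)]$. At first order, $E_2^+=0$ is $Z_+\beta_{+,1}=-v_{+,1}\varpi_+$. Its only slow divisor is $r(j)$, so
\[
\beta_{+,1}=e^{i\psi}\big(i\Gamma/r(j)+O(1)\big)+{\rm c.c.}
\]
At second order, $c_{+,2}=[\Pi_0(v_{+,1}\pa_x\beta_{+,1})]+O(1)=2j\Gamma^2/r(j)+O(j)$. Together with \eqref{Om2} and Lemma \ref{asy}, this gives in both cases
\begin{equation}\label{tw}
r(j)_2=-\frac{d^2\,\Gamma^2}{3\,\sB}\,j^{2d-1}\big(1+O(1/j)\big)\,.
\end{equation}

\noindent{\sc Step 3: the potential.} Say that a function of $X^0$ has \emph{type} $(p_1,p_2)$ if $f_1=O(j^{p_1})$ and $\Pi_0f_2=O(j^{p_2})$. Under products the two exponents become $\max(p_1,p_1')$ and $\max(p_2,p_2',p_1+p_1')$, and similarly under smooth functions. Applying $\pa_x$ gives the type $(p_1+1,p_2)$. Applying $Z_+$ gives the type $(p_1,\max(p_2,p_1+1))$, and leaves the type unchanged if $d=1$, since then $v_+=1$.

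\emph{Let $d=2$.} The functions $g_l,v_\pm$ have type $(0,0)$. So $b_\pm,V$ have type $(0,1)$, by \eqref{bV}. On the harmonics $\pm1$, inverting $Z_-$ costs nothing and inverting $Z_+$ costs $j$. On the harmonic zero neither costs anything. From $E_2=E_3=0$ we get that $\beta_-,\alpha_-,c_-$ have type $(0,1)$, and that $\beta_+,\alpha_+,c_+$ have type $(1,2)$. This proves the bounds on $c_{\pm,2}$ and on $\br_2=\omega_2'-c_{+,2}\,\bj$.

The first $n$ components $\Theta'$ of $\Theta$ have type $(1,2)$. By \eqref{jac}, $\rho_+$ has type $(1,2)$ and $\rho_-$ has type $(2,3)$. We claim that
\begin{equation}\label{M}
M_{+,1}=O(j)\,,\qquad M_{-,1}=O(j^2)\,,\qquad \Pi_0M_{\pm,2}=O(j^3)\,.
\end{equation}
The first two bounds follow from the definition of $M_\pm$. Indeed the unperturbed $M_\pm$ do not depend on $\theta_{n+1}$, so at first order $\Theta$ enters only through $\Theta_1'=O(j)$. For the third, change variables in the Fourier integral:
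\[
\hat M_\pm(\ell,0)={\rm mean}\big(e^{-i\ell\cdot\Theta'}\,(M_\pm\circ\Theta)\det D\Theta\big)\,.
\]
By \eqref{jac}, the Jacobian cancels the denominators $\rho_\pm$, and $(M_\pm\circ\Theta)\det D\Theta$ has type $(2,3)$. So the coefficient of $a^2$ is the integral on $\T^n$ of the unperturbed $e^{-i\ell\cdot\Theta'}$ against a quadratic polynomial in $\ell$ with coefficients $O(j^3)$. It is therefore $O(j^3\jp\ell^{-s})$ for all $s$.

\emph{Let $d=1$.} Now $\Theta$ is the identity, $\br_2=\omega_2'=O(1)$, and $b_\pm,V$ have type $(0,0)$. Let $G:=\diag(e^{\alpha_\pm-\alpha_{\pm,0}})$. By $E_3=0$,
\[
G^{-1}\cD G=\cD^\flat+\begin{pmatrix}b_+-Z_+\alpha_{+,0}&Ve^{\alpha_{+,0}-\alpha_{-,0}}\\-e^{\alpha_{-,0}-\alpha_{+,0}}&b_--Z_-\alpha_{-,0}\end{pmatrix},
\]
and this potential has type $(0,0)$. In Step 4 we replace $\cD,\Phi$ by $G^{-1}\cD G$ and $G^{-1}\Phi$, which does not change $\cN$.

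\smallskip\noindent{\sc Step 4: the normal frequencies.} Let $\cN^{\rm lift}$ be the value of $\cN$ at $a=0$, and write
\[
\Phi=\Phi_0(I+aW_1+a^2W_2+\dots)\,,\qquad \Phi_0^{-1}\cD\Phi_0=\cN^{\rm lift}+aT_1+a^2(\cD_2^\flat+T_2)+\dots
\]
The first two orders of $E_4=0$ are
\[
[\cN^{\rm lift},W_1]+T_1=N_1\,,\qquad [\cN^{\rm lift},W_2]+T_2+T_1W_1-W_1N_1=i\diag(r_{z,2})+N_2\,.
\]
The rows and columns of $N$ at a normal site $z$ vanish. Hence $ir_{z,2}$ is the entry $(0;z,z)$ of $T_2+T_1W_1$. The symbol $\Phi_0T_2$ is the sum of $[\cD_2^\flat,\Phi_0]$, which does not involve $\Omega_2$, and of the second order potential times $\Phi_0$. By Step 3, the contribution of $T_2$ is $O(j^{2d-1})$.

The column $z$ of $W_1$ is obtained from that of $-T_1$ by applying $(i\Delta)^{-1}-(i\Delta)^{-2}N$. Consider its entry at the site $z'$, with index $(\ell,\pm1)$. Then $|\Delta|\geq C^{-1}\jp\ell^{-C}$, unless $\ell=0$ and $z,z'$ are both right. In that case, which we call slow, Lemma \ref{slow}(ii) gives
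\[
|\Delta|^{-1}\le C\min(\jp\eta,\jp{\eta'},j)\,.
\]
If $d=1$, the entries of $T_1$ are $O(\jp\ell^{-s})$ for all $s$. So $T_1W_1$ contributes $O(j)$, as claimed.

Let $d=2$. Put $\epsilon_z^\pm:=1$ if $\sigma=\pm$, and $\epsilon_z^\pm:=\jp\eta^{-1}$ otherwise. By \eqref{M} and $\Phi_0^{\pm1}\in I+\cS^{-1}$, the entry of $T_1$ from $z$ to $z'$ is bounded by
\[
C_s\jp\ell^{-s}\big(j\,\epsilon_{z'}^+\epsilon_z^-+j^2\,\epsilon_{z'}^-\epsilon_z^+\big)\,.
\]
Since $\epsilon_z^+\epsilon_z^-=\jp\eta^{-1}$, the product of the entries from $z$ to $z'$ and back is at most
\begin{equation}\label{prod}
C_s\jp\ell^{-s}\Big(\frac{j^4}{\jp\eta\jp{\eta'}}+j^3(\epsilon_z^-\epsilon_{z'}^+)^2+j^3(\epsilon_z^+\epsilon_{z'}^-)^2\Big)\,.
\end{equation}
We have $\jp\eta+\jp{\eta'}\geq C^{-1}j/\jp\ell$. So \eqref{prod} is $O(j^3\jp\ell^{1-s})$, and the terms that are not slow sum to $O(j^3)$. The same bound holds for the terms containing $N$, whose two intermediate sites are old tangential ones and so are bounded. In the two slow terms, \eqref{prod} is at most
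\[
C\big(j^4\jp\eta^{-1}\jp{\eta'}^{-1}+j^3\jp\eta^{-2}+j^3\jp{\eta'}^{-2}\big)\,.
\]
Multiplied by $\min(\jp\eta,\jp{\eta'})$, this is again $O(j^3)$.
\end{proof}

\section{Proof of Theorem \ref{KAM}}

Each set removed below has relative measure at most $\e/10$. Let $\lambda=\lambda(n+1)$ be given by Proposition \ref{inv}, and let $A:=100\lambda$.

\subsection{Choice of the new site}

Consider the divisors of the lifted solution with $1\le|k|\le3$ that are not slow. By Lemmas \ref{slow}(i) and \ref{meas}, there is $\gamma>0$, independent of $j$, such that for each large $j$ they satisfy (A2) outside a small subset of $\cP$. We apply Proposition \ref{twist} with this $\gamma$.

Set $\zeta:=a^2$. At $\zeta=0$, the jet in the variables $(\xi,\zeta)$ of a frequency of $X^0$ is $(\cJ f,f_2)$. We call it the \emph{full jet}. Let
\[
f=\br\cdot\ell+kr(j)+cp+\text{(at most two terms $\pm r_z$)}
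\]
be a Melnikov function with $n+1$ sites, and suppose that its full jet vanishes. From $\cJ f=0$ and (A3) we get $|\ell|+|p|\le C(1+|k|/j)$. From $f_2=0$ and Proposition \ref{twist} we get $|k|\le C+C(|\ell|+|p|)/j$. So for large $j$,
\begin{equation}\label{K0}
|k|\le K_0\,,\qquad\text{with $K_0$ independent of $j$ and $K$.}
\end{equation}

Now fix $K>\max(K_0,3A)$. Then fix a large $j$ as in Lemma \ref{slow}(iii), with $K+3$ in place of $K$. By that lemma, and by (A2) and (A4) when $k=0$, every Melnikov function with $|k|\le K+3$ has $\cJ f\neq0$ on $\cP$. From now on constants may depend on $j$.

By the compactness argument and Lemma \ref{meas}, the divisors with $|k|\le K+3$ satisfy (A2) outside a second small set. Let $\cP'$ be a compact subset of what remains, of almost the same measure. Lemma \ref{series} gives $X^0$ on $\cP'$. We record two facts about the full jets on $\cP'$.
\begin{itemize}
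\item The full jets of $(\br,c,r(j))$ form a basis of $\R^{n+2}$. Indeed, the old block of their matrix is invertible by (A3), and its Schur complement is $r(j)_2+O(j^{-1}j^{2d-2})\neq0$. The same holds with $c_+$ in place of $c$.
\item No Melnikov function has a vanishing full jet, by \eqref{K0} and the choice of $j$. By the compactness argument, these full jets are bounded away from zero.
\end{itemize}
The frequencies of $X^0$ are $f(\xi)+\zeta f_2(\xi)+O(\zeta^2)$, with Lipschitz coefficients. So on the product of a small ball of $\cP'$ with $[\delta,2\delta]$, they are close in Lipschitz norm to the affine functions defined by the full jets. Hence Lemma \ref{meas} applies to all divisors, with a constant independent of $\delta$. It also applies to any family that differs from $X^0$ by $O(\delta)$ in Lipschitz norm with respect to $(\xi,\zeta)$.

\subsection{The iteration}

We use a Nash--Moser scheme of the type in \cite{SR}. Norms are Lipschitz in $(\xi,a)$; passing to $(\xi,\zeta)$ costs a factor $\delta^{-1/2}$. Put
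\[
R_0:=\delta^{-3/2}\,,\qquad R_{\nu+1}:=R_\nu^{3/2}\,,\qquad \cQ_0:=\cP'\times[\delta,2\delta]\,.
\]
Given $X^\nu$ on $\cQ_\nu$, let $\cQ_{\nu+1}$ be the compact subset where $X^\nu$ is $R_\nu$-non-resonant. On $\cQ_{\nu+1}$ set $X^{\nu+1}:=X^\nu+S_\nu H^\nu$. Here $H^\nu$ is given by Proposition \ref{inv} with $R=R_\nu$, and $S_\nu$ is the truncation to Fourier indices of length at most $R_\nu$. We prove by induction that, for small $\delta$,
\begin{equation}\label{ind}
e_\nu:=\|E(X^\nu)\|_0\le R_\nu^{-A}\,,\qquad \|X^{\nu+1}-X^\nu\|_s\le C_sR_\nu^{-A/2}\quad\forall s\,,
\end{equation}
with $C_s$ independent of $\nu$ and $\delta$. The first bound holds for $\nu=0$, since $e_0\le C\delta^{K/2}$ and $K>3A$.

Assume the first bound up to $\nu$ and the second below $\nu$. Then $X^\nu-X^0=O(\delta^{3A/4})$ in every norm. With Lemma \ref{series}, this gives the hypotheses of Proposition \ref{inv}. By \eqref{H1} and the smoothing, for $s\geq2\lambda$ and $\nu'<\nu$,
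\[
1+\|X^{\nu'+1}\|_s\le C_sR_{\nu'}^{3\lambda}(1+\|X^{\nu'}\|_s)\,.
\]
Since $R_0\cdots R_{\nu-1}\le R_\nu^2$, we obtain $1+\|X^\nu\|_s\le C_s^{\nu+1}R_\nu^{6\lambda}\le C_s'R_\nu^{7\lambda}$ for every $s$. Interpolating between $\|\cdot\|_0$ and $\|\cdot\|_{10s}$, and using \eqref{H1} again,
\[
\|E(X^\nu)\|_s\le C_sR_\nu^\lambda e_\nu^{9/10}\,,\qquad \|H^\nu\|_s\le C_sR_\nu^{9\lambda}e_\nu^{9/10}\,.
\]
This gives the second bound in \eqref{ind}. By Taylor's formula and \eqref{H2},
\[
e_{\nu+1}\le CR_\nu^{18\lambda}e_\nu^{9/5}+C_sR_\nu^{10\lambda-s}\,.
\]
With $s=2A+10\lambda$, this is at most $R_{\nu+1}^{-A}$ for small $\delta$. The induction is complete.

By \eqref{ind}, $X^\nu$ converges in every norm on $\cQ_\infty:=\bigcap\cQ_\nu$. The limit $X_+$ is an admissible solution, and it satisfies \eqref{close} and (A1). By Lemma \ref{meas},
\[
|\cQ_0\setminus\cQ_\infty|\le C{\textstyle\sum_\nu}R_\nu^{-1}\le C\delta^{3/2}\,,
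\]
which is small compared with $|\cQ_0|=\delta|\cP'|$. Lemma \ref{meas}, applied to $X_+$, gives (A2) after one more small removal.

A Lipschitz function coincides with a $C^1$ function outside a set of arbitrarily small measure \cite[3.1.16]{F}. We apply this to the countably many functions $c_\pm,r_z$, and keep a compact set of density points of the set where all of them coincide. At these points the gradients are bounded by the Lipschitz constants, so $|\cJ r_z|\le C/\jp\eta$. Moreover the jets at $(\xi,\zeta)$ differ from the full jets at $\xi$ by $O(\delta)$, uniformly in $z$. So (A3) and (A4) follow from the two facts above, and from the lower bound by a multiple of $1+|\ell|+|k|+|p|$ that they imply. Theorem \ref{KAM} is proved.

\section{Proof of Theorem \ref{main}}

Start from the trivial family with $n=0$, and apply Theorem \ref{KAM} repeatedly, with $\e2^{-n-2}$ in place of $\e$. We get sites $j_n$, numbers $\delta_n$, and families $X^{(n)}$ on compact sets $\cP_n\subset\cP_{n-1}\times[\delta_n,2\delta_n]$. For $\ell\neq0$, the function $\omega^{(n)}\cdot\ell=\br\cdot\ell+c_+\bj\cdot\ell$ has a nonzero jet by (A3), so its zero set is null. Removing a further relative measure $\e2^{-n-2}$, we may assume that $\omega^{(n)}$ is rationally independent on $\cP_n$. The set
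\[
\cP:=\{\xi:(\xi_1,\dots,\xi_n)\in\cP_n\ \forall n\}
\]
is compact and has probability at least $1-\e$.

Each $\delta_n$ is chosen after $j_n$ and may be arbitrarily small. By \eqref{close}, we can therefore arrange the following, uniformly on $\cP$.
\begin{enumerate}
\item[(1)] The $n$-th step changes $\omega_1,\dots,\omega_{n-1}$ and $c_\pm$ by less than $\e_02^{-n}$, where $\e_0\le\e$ is small. The same holds in sup norm for the derivatives in $(t,x)$, up to order $n+s+5$, of $U,\alpha_\pm,\beta_\pm$. It also holds for $\Phi^{\pm1}$ and $N$ in the norm $\sum_\ell\jp{\bj\cdot\ell}\sup_\eta\jp\eta|W(\ell,\eta)|$.
\item[(2)] For $\ell\in\Z^n$ with $0<|\ell|\le n$, all later steps together change $\omega\cdot\ell$ by less than half of $|\omega^{(n)}\cdot\ell|$.
\item[(3)] By \eqref{close}, $U^{(n)}$ has a nonzero Fourier coefficient with last index equal to $1$. All later steps together change the largest of these by less than half of its modulus.
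\end{enumerate}

\noindent{\bf Existence.} By (1), $\omega^{(n)}$ converges componentwise to some $\omega$. Each $\pa_x^p\pa_t^qU^{(n)}$ converges uniformly to a continuous function $U^{p,q}$ on $\T^\N$. So, for the solutions $u^{(n)}:=U^{(n)}(\varphi+\bj x-\omega^{(n)}t)$,
\[
\pa_x^p\pa_t^qu^{(n)}(t,x)\longrightarrow U^{p,q}(\varphi+\bj x-\omega t)
\]
locally uniformly. With $U:=U^{0,0}$, this proves item 1. It also proves that $\varphi\mapsto(u_\varphi,\pa_tu_\varphi)_{|t=0}$ is continuous into $C^\infty(\T)^2$.

\smallskip\noindent{\bf Infinite dimension.} By (2), the $\omega_n$ are rationally independent. By (3), for each $n$ the Fourier spectrum of $U$ contains a vector $(\ell_1,\dots,\ell_{n-1},1,0,\dots)$. So the time frequencies of $u_\varphi$ span an infinite dimensional space over $\mathbb Q$, and $u_\varphi$ is not quasi-periodic.

Suppose that $u_\varphi$ and $u_{\varphi'}$ have the same Cauchy data. Their difference solves a linear strictly hyperbolic equation, so it vanishes. By Kronecker's theorem, $U(\varphi+\cdot)=U(\varphi'+\cdot)$. Evaluating the Fourier coefficients at the above vectors, we find successively $\varphi_1=\varphi_1'$, $\varphi_2=\varphi_2'$, and so on. A continuous injection of a compact space is an embedding, which proves item 2.

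\smallskip\noindent{\bf Linear stability.} Let $h$ be a smooth solution of the equation linearized at $u^{(n)}$. Use the coordinates $(t',x')=(t+\mathsf t,x+\mathsf x)$ on $\R\times\T$. The identity $\cD\cA=\cB L$ is local, so $w:=\cA h$ solves $\cD w=0$. At each time $t'$, a symbol $W$ acts on functions of $x'$ by
\[
e^{i\eta x'}y\mapsto{\textstyle\sum_\ell}\ e^{i\ell\cdot(\varphi+\bj x'-\omega^{(n)}t')}\,e^{i\eta x'}\,W(\ell,\eta)y\,.
\]
By (1), $\Phi^{\pm1}$ and $N$ are bounded on $L^2\times H^1$, uniformly in $n$ and $t'$. The function $y:=\Phi^{-1}w$ solves $\cN y=0$. Since $[\cN_0,N]=0$ and $N^2=0$,
\[
y(t')=e^{-it'\diag(\Lambda_z)}\big(I-t'N_{|t'=0}\big)y(0)\,.
\]
Thus $\|w(t')\|_{L^2\times H^1}\le C(1+|t'|)\|w(0)\|_{L^2\times H^1}$.

This norm is equivalent to the sum of the $L^2$ norms of $h,h_x,h_t$ on the curve $t'={\rm const}$. By (1), these curves are uniformly spacelike and $|t'-t|\le1$. The standard energy estimate on unit time intervals then gives the inequality of item 3 for $u^{(n)}$, with a constant independent of $n$. The coefficients of the linearized equations converge in $C^\infty$ on compact time intervals, so the inequality passes to the limit. It extends to all data in $H^1\times L^2$ by density. This completes the proof of Theorem \ref{main}.

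\end{document}
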